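\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{The weak maximum principle forces elliptic systems to decouple in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dirichlet problem for real symmetric strongly elliptic systems of $N$ equations with constant coefficients in $\R^n$ is studied. We prove that for $N=o(n)$ the weak (Agmon--Miranda) maximum principle on Lipschitz domains with a single conical point can hold only if the symbols of the normalized system asymptotically commute. The same is true of $L^p$ solvability for all large $p$. The Lam\'e system shows that the condition $N=o(n)$ is sharp. For fixed $N$ the system must lie within $C\log n/n$ of a system of $N$ scalar equations, and this rate is optimal. We also show that the largest ball about the Laplacian in which the principle holds on all Lipschitz domains has radius $(1+o(1))\log n/n$.
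\end{abstract}

\section{Introduction}

This paper is concerned with the second order system
\begin{equation}\label{sys}
Lu=-\sum_{k,l=1}^nA_{kl}\,\partial_k\partial_lu=0,\qquad u:D\to\R^N .
\end{equation}
Throughout, $n\ge4$, $D\subset\R^n$ is a bounded Lipschitz domain with connected boundary, and $A_{kl}=A_{lk}$ are constant real symmetric $N\times N$ matrices. We write $A(\xi,\eta)=\sum A_{kl}\xi_k\eta_l$ and $A(\xi)=A(\xi,\xi)$, and assume the Legendre--Hadamard condition
\begin{equation}\label{ell}
K^{-1}|\xi|^2I\le A(\xi)\le K|\xi|^2I,\qquad \xi\in\R^n.
\end{equation}

The Dirichlet problem is called {\it $L^p$ solvable} on $D$ if every $f\in L^p(\partial D)$ is the nontangential limit, almost everywhere, of a solution $u$ with $\|u^*\|_{L^p}\le C\|f\|_{L^p}$. Here
$$u^*(z)=\sup\{|u(x)|:\ x\in D,\ |x-z|<2\,{\rm dist}(x,\partial D)\},\qquad z\in\partial D.$$
The {\it weak maximum principle} holds on $D$ if for every continuous $f$ the solution of the $L^2$ problem is continuous in $\overline D$ and
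$$\|u\|_{C(\overline D)}\le C\|f\|_{C(\partial D)}.$$
The constants may depend on $L$ and $D$ in any way.

For a single equation, Dahlberg's theorem \cite{D} and the classical maximum principle give solvability for $2-\varepsilon<p\le\infty$. For systems, Rellich identities give solvability for $p$ near $2$ \cite{DKV,G}. In three dimensions the full range and the weak maximum principle were obtained by Dahlberg and Kenig \cite{DK}, and for the Stokes system by Shen \cite{S1}. For $n\ge4$, Shen \cite{S2} proved solvability for $2-\varepsilon<p<\frac{2(n-1)}{n-3}+\varepsilon$. Dindo\v s and Maz'ya \cite{DM} obtained the full range in every dimension for the Lam\'e and Stokes systems on domains with one conical point, and took this as evidence for the same range on Lipschitz domains.

These results raise the question of which systems obey the weak maximum principle in high dimensions. There is a trivial class. The substitution $u=Sv$, with $S$ a constant invertible matrix, replaces $A$ by $S^TAS$. We call $L$ {\it decoupled} if some $S$ makes all the matrices $A(\xi)$ diagonal. The same substitution allows us to assume that $L$ is {\it normalized}, which means that
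$$\frac1n\sum_{k=1}^nA_{kk}=I .$$
A normalized system is decoupled exactly when the matrices $A(\xi)$ commute with one another.

Our main result, Theorem \ref{main}, says that asymptotically there are no other examples with $N=o(n)$. Suppose that a normalized system satisfies the weak maximum principle on all Lipschitz domains that are smooth apart from one circular conical point. Then for all unit vectors $\xi,\eta$
\begin{equation}\label{comm}
\|A(\xi)A(\eta)-A(\eta)A(\xi)\|\le\frac{C(K)}{\log(2+n/N)},
\end{equation}
where $\|\cdot\|$ is the operator norm. Moreover there is a normalized decoupled symbol $A^0$ with
\begin{equation}\label{dist}
\|A(\xi)-A^0(\xi)\|\le C(K,N)\,\frac{\log n}{n},\qquad|\xi|=1.
\end{equation}
Thus {\it every} system with a definite amount of coupling has an unbounded solution with smooth data on a Lipschitz domain, once $n$ exceeds a fixed multiple of $N$. The theorem of \cite{DM} is therefore exceptional. It is possible only because the number of Lam\'e equations is comparable to the dimension.

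Theorem \ref{radius} locates the transition. For fixed $N\ge2$, all normalized systems within distance
$$\frac{\log n-2\log\log n-C(N)}{n}$$
of the Laplacian satisfy the weak maximum principle on every Lipschitz domain. Some system at distance $(\log n+C)/n$ violates it at a conical point. In particular the rate in (\ref{dist}) is optimal. We do not know the best rate in (\ref{comm}), and we make no assertion about the Lam\'e or Stokes systems on general Lipschitz domains.

Rigidity theorems are known for exact properties of solutions, such as the maximum modulus principle with constant one \cite{MK} and positivity of the semigroup \cite{AES}. Our hypothesis is qualitative, and we pass from it to an exact property, namely that the fundamental matrix is positive semidefinite. This step rests on an idea of Maz'ya, Nazarov and Plamenevskii \cite{MNP}, who found the asymptotics of the small eigenvalues outside a slender cone. Maz'ya and Nazarov \cite{MN} applied it to a fourth order equation whose fundamental solution changes sign; see also \cite{GRS}. The main new point is that in high dimensions the moments of the fundamental matrix are high powers of the symbol. H\"older's inequality for these moments then prevents the eigenspaces of $A(\xi)$ from turning. For the positive result we use Maz'ya's method of weighted positivity, in the form given by Luo and Maz'ya \cite{LM}. The sharp constant comes from a Gaussian formula for the fundamental matrix and an improved Poincar\'e inequality on the sphere.

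In section 2 we study the operator pencil outside a thin cone. In section 3 we derive (\ref{comm}) and (\ref{dist}) from the positivity of the fundamental matrix. Section 4 contains the estimates for systems close to the Laplacian. The main theorems are stated and proved in section 5.

\section{The operator pencil outside a thin cone}

Let $\Sp$ be the unit sphere in $\R^n$ and write $x=r\omega$, $\omega\in\Sp$. The fundamental matrix $\Gamma$ of $L$ is the inverse Fourier transform of $A(\xi)^{-1}$. It is real, symmetric, even, smooth away from the origin and homogeneous of degree $2-n$. Pairing it with a Gaussian shows that
$$G=\int_\Sp\Gamma\,d\omega$$
is positive definite. We write $\Gamma\ge0$ if $\Gamma(x)$ is positive semidefinite for all $x\ne0$.

The pencil of $L$ is ${\cal L}(\lambda)\phi=r^{2-\lambda}L(r^\lambda\phi(\omega))$. It is a quadratic polynomial in $\lambda$, and ${\cal L}(\lambda)-{\cal L}(0)$ is an operator of order at most one. We shall need the identities
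\begin{equation}\label{id}
\int_\Sp\Gamma\,{\cal L}(0)\phi\,d\omega=0,\qquad
\int_\Sp\Gamma\,{\cal L}'(0)c\,d\omega=-c,\quad c\in\C^N .
\end{equation}
Both follow from $\int\Gamma\,Lw\,dx=w(0)$ with $w=\chi(r)\phi(\omega)$, because $Lw=r^{-2}{\cal L}(r\partial_r)w$. For the first, take $\chi\in C_0^\infty(0,\infty)$ with $\int\chi\,dr/r=1$. For the second, take $\phi=c$ and a compactly supported $\chi$ equal to one near $0$.

For $e\in\Sp$ and $0<\theta<\pi/2$ put
$$\Omega_\theta=\{\omega\in\Sp:\omega\cdot e<\cos\theta\},\qquad
{\cal K}_{e,\theta}=\{r\omega:r>0,\ \omega\in\Omega_\theta\}.$$
The next theorem is a result of the type established in \cite{MNP}. We give a direct proof of the statement we need.

\begin{theorem}\label{cone}
Suppose that $\Gamma(e)$ has a negative eigenvalue. Then there are $\theta>0$, a number $\lambda$ with $-1/2<{\rm Re}\,\lambda<0$, and a nonzero $\psi\in C^\infty(\overline{\Omega_\theta};\C^N)$ such that
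$$L(r^\lambda\psi(\omega))=0\quad\mbox{in }{\cal K}_{e,\theta},\qquad\psi=0\quad\mbox{on }\partial\Omega_\theta.$$
\end{theorem}

\noindent{\it Proof.} Let $H=H^1(\Sp;\C^N)$. Denote by $(\cdot,\cdot)$ the $L^2(\Sp)$ pairing, by $\langle\phi\rangle$ the mean of $\phi$, and by $\nabla_k$ the components of the tangential gradient. By G\aa rding's inequality, for large $C_0$
$$[\phi,\psi]=\sum_{k,l}(A_{kl}\nabla_l\phi,\nabla_k\psi)+C_0(\phi,\psi)$$
is an equivalent inner product on $H$. Define $T(\lambda):H\to H$ by
$$[T(\lambda)\phi,\psi]=({\cal L}(\lambda)\phi+\langle\phi\rangle,\psi).$$
Then $T(\lambda)=I+V(\lambda)$, where $V$ is a polynomial with compact coefficients.

The operator $T(0)$ is invertible. Indeed, if ${\cal L}(0)\phi+\langle\phi\rangle=0$, then (\ref{id}) gives $G\langle\phi\rangle=0$. So $\langle\phi\rangle=0$ and $\phi(x/|x|)$ is a bounded solution of (\ref{sys}) in $\R^n\setminus\{0\}$. Its singularity is removable, hence $\phi$ is constant, and so $\phi=0$.

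For small $\lambda$ and $c\in\C^N$, let $\phi$ solve ${\cal L}(\lambda)\phi+\langle\phi\rangle=c$ on $\Sp$. In the error terms below we take $|c|=1$. By elliptic regularity $\phi$ is holomorphic in $\lambda$ with values in $C^1(\Sp)$, and $\phi=c+O(|\lambda|)$. Hence by (\ref{id})
\begin{equation}\label{free}
G(c-\langle\phi\rangle)=\int_\Sp\Gamma\,({\cal L}(\lambda)-{\cal L}(0))\phi\,d\omega=-\lambda c+O(|\lambda|^2).
\end{equation}

Now we impose the boundary condition. Let $\Pi$ be the orthogonal projection of $H$ onto the orthogonal complement of $H^1_0(\Omega_\theta)$, and let $\kappa=\theta^{n-3}$. Using a cut-off function at scale $\theta$ around $e$ we find
\begin{equation}\label{cap}
\|\Pi\psi\|_H\le C\kappa^{1/2}\big(|\psi(e)|+\theta\|\psi\|_{C^1}\big),\qquad\psi\in C^1(\Sp).
\end{equation}
Thus $\Pi\to0$ strongly as $\theta\to0$, and $\|\Pi V(\lambda)\|\to0$ uniformly for $|\lambda|\le1$. Since $\Pi c=c$ on $\Sp\setminus\Omega_\theta$, the embedding $H\subset L^{2(n-1)/(n-3)}$ gives $\|\Pi c\|_H\ge C^{-1}\kappa^{1/2}$. So the real symmetric matrix $E_\theta$ defined by
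$$[\Pi c,\Pi c']=\kappa\,E_\theta c\cdot c',\qquad c'\in\R^N,$$
satisfies $C^{-1}I\le E_\theta\le CI$.

For small $\theta$ and $\lambda$ put $w=(T-\Pi V)^{-1}\Pi\phi$. Then $\|w\|_H\le C\kappa^{1/2}$ and
$$w+(I-\Pi)Vw=\Pi\phi,\qquad Tw=\Pi\phi+\Pi Vw.$$
The first equality gives $\Pi w=\Pi\phi$, so $\phi-w\in H_0^1(\Omega_\theta)$. The second shows that $Tw$ is orthogonal to $H^1_0(\Omega_\theta)$. Therefore
\begin{equation}\label{red}
{\cal L}(\lambda)(\phi-w)=c-\langle\phi\rangle+\langle w\rangle=:m_\theta(\lambda)c\qquad\mbox{in }\Omega_\theta,
\end{equation}
where $m_\theta$ is a holomorphic $N\times N$ matrix function.

Let $\lambda=\kappa z$ with $z$ in a bounded set, and fix $c'\in\R^N$. By (\ref{id}),
$$[Tw,\Gamma c']=G\langle w\rangle\cdot c'+O(|\lambda|\kappa^{1/2}),$$
while by (\ref{cap})
$$[Tw,\Gamma c']=[\Pi\phi+\Pi Vw,\Pi\Gamma c']=\kappa\,E_\theta c\cdot\Gamma(e)c'+o(\kappa).$$
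Together with (\ref{free}) this yields, locally uniformly in $z$,
$$\kappa^{-1}G\,m_\theta(\kappa z)=\Gamma(e)E_\theta-zI+o(1).$$
Choose a sequence $\theta\to0$ along which $E_\theta\to E$. The matrix $\Gamma(e)E$ is similar to $E^{1/2}\Gamma(e)E^{1/2}$, so it has an eigenvalue $z_0<0$. By Hurwitz's theorem $\det m_\theta$ has a zero $\lambda=\kappa(z_0+o(1))$. Take a unit vector $c$ in the kernel of $m_\theta(\lambda)$. Then $\psi=\phi-w=c+o(1)$ is nonzero and, by (\ref{red}), solves ${\cal L}(\lambda)\psi=0$ in $\Omega_\theta$. It is smooth up to $\partial\Omega_\theta$ by elliptic regularity.\eop

\section{Systems with a nonnegative fundamental matrix}

In this section $[X,Y]=XY-YX$. Our aim is the following result.

\begin{theorem}\label{rigid}
If $L$ is normalized and $\Gamma\ge0$, then (\ref{comm}) and (\ref{dist}) hold.
\end{theorem}

We begin with a formula for the moments of $\Gamma$, which does not require the normalization. Let $F\subset\R^n$ be a proper subspace of dimension $m$, and let $j\ge1$ be an integer with $2j+2<m$. For $\eta\in F^\perp$ consider the coefficient of $t^{2j}$ in the Taylor series of
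$$A(\omega+it\eta)^{-1}=\big(A(\omega)+2itA(\omega,\eta)-t^2A(\eta)\big)^{-1}.$$
Denote by $M(\eta)$ the mean of this coefficient over the unit vectors $\omega\in F$. It is a polynomial in $\eta$. Note that
\begin{equation}\label{model}
M(\eta)=A(\eta)^j\quad\mbox{if $A(\omega)=I$ and $A(\omega,\eta)=0$ for all unit $\omega\in F$.}
\end{equation}

\begin{lemma}\label{mom}
If $\Gamma\ge0$, there is a positive semidefinite matrix function $\mu$ on $F^\perp$, with $(1+|x|)^{2j}\mu$ integrable, such that
\begin{equation}\label{moment}
M(\eta)=\int_{F^\perp}(\eta\cdot x)^{2j}\mu(x)\,dx .
\end{equation}
Consequently, for $\eta,\zeta\in F^\perp$ and $v\in\R^N$,
\begin{equation}\label{hold}
|\partial_\zeta M(\eta)v\cdot v|\le2j\,(M(\eta)v\cdot v)^{1-\frac1{2j}}\,(M(\zeta)v\cdot v)^{\frac1{2j}}.
\end{equation}
\end{lemma}

\noindent{\it Proof.} Put $\mu_0(x)=\int_F\Gamma(x+y)e^{-|y|^2/2}dy$. This function is nonnegative, locally integrable and $O(|x|^{2-n})$. Since $\dim F^\perp=n-m$ and $2j+2<m$, its moments up to order $2j$ are finite. We have, with $c>0$,
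$$\int_{F^\perp}e^{-ix\cdot\xi}\mu_0(x)\,dx=c\int_FA(\xi+y)^{-1}e^{-|y|^2/2}dy,\qquad\xi\in F^\perp .$$
To see this, insert $e^{-\delta|x|^2}$ on the left, apply Parseval's formula and let $\delta\to0$, noting that the right side is bounded and continuous in $\xi$.

Set $\xi=t\eta$ and differentiate $2j$ times at $t=0$. This is allowed, because the $k$-th derivative of $A(t\eta+y)^{-1}$ is $O(|y|^{-2-k})$ uniformly in $t$. The left side becomes $(-1)^j\int(\eta\cdot x)^{2j}\mu_0\,dx$. In polar coordinates on $F$ the right side becomes a positive multiple of $(-1)^jM(\eta)$. This proves (\ref{moment}). Differentiating (\ref{moment}) and applying H\"older's inequality for the measure $(\mu v\cdot v)\,dx$ gives (\ref{hold}).\eop

We shall use (\ref{hold}) to bound the symmetric matrix
$$Y=A^{-j/2}\,\partial_\zeta(A^j)\,A^{-j/2},\qquad A=A(\eta).$$
If $v,w$ are unit eigenvectors of $A(\eta)$ with eigenvalues $a\ne b$, the product rule gives
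\begin{equation}\label{entry}
v\cdot Yw=\frac{2\sinh(js/2)}{a-b}\;v\cdot(\partial_\zeta A)w,\qquad s=\log\frac ab .
\end{equation}

\noindent{\it Proof of (\ref{comm}).} Here constants depend only on $K$. Fix unit vectors $\eta,\zeta$, and let $F$ be the orthogonal complement of a two-dimensional plane containing them. For unit $\omega\in F$ set
$$\delta(\omega)=\|A(\omega)-I\|+\|A(\omega,\eta)\|+\|A(\omega,\zeta)\|.$$

We claim that the mean of $\delta$ is at most $C\sqrt{N/n}$. The argument is the one used for Dvoretzky's theorem \cite{MS}. The three matrices in the definition of $\delta$ are symmetric, and by the normalization their means are $O(1/n)$, $0$ and $0$. For a fixed unit $v\in\R^N$, their quadratic forms at $v$ are $2K$-Lipschitz functions of $\omega$. By L\'evy's inequality each deviates from its mean by more than $t$ with probability at most $Ce^{-cnt^2}$. The norm of a symmetric matrix is at most twice the largest modulus of its quadratic form on a $1/4$-net of the unit sphere of $\R^N$, and there is such a net with at most $9^N$ points. Summing over the net and integrating in $t$ proves the claim.

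Let $\xi=\zeta$, or $\xi=\eta+z\zeta$ with $z\in\C$, $|z|\le1$. On the circle $|t|=(16K^2)^{-1}$, the matrices $A(\omega+it\xi)$ and $I-t^2A(\xi)$ differ by at most $\delta(\omega)$ and have inverses of norm at most $2K$. Cauchy's formula in $t$ gives
$$\|M(\xi)-A(\xi)^j\|\le C(16K^2)^{2j}\sqrt{N/n}\le\tfrac12K^{-j}C_1^j\sqrt{N/n}$$
for a suitable $C_1\ge2$. Cauchy's formula in $z$ gives the same bound for $\partial_\zeta(M-A^j)(\eta)$.

We may assume $\sqrt{n/N}\ge C_1^3$, since otherwise (\ref{comm}) is trivial. Let $j\ge3$ be the largest integer with $C_1^j\le\sqrt{n/N}$. Then $n\ge4^j$, so $2j+2<n-2$. At both $\eta$ and $\zeta$ we have $M\le\frac32A^j$, and by (\ref{ell}) $A(\zeta)^j\le K^{2j}A(\eta)^j$. So (\ref{hold}) implies
$$|\partial_\zeta(A^j)v\cdot v|\le\big(3jK+\tfrac12\big)A^jv\cdot v,\qquad\mbox{whence}\quad\|Y\|\le4jK .$$

Next we pass from $Y$ to a commutator without losing a factor that depends on $N$. By (\ref{entry}),
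$$v\cdot[A,\partial_\zeta A]w=\frac{ab}{j^2}\,g_j(js)\;v\cdot Yw,\qquad
g_j(\sigma)=\frac{2j^2\sinh^2(\sigma/2j)}{\sinh(\sigma/2)} .$$
This also holds for $a=b$, with $g_j(0)=0$. For $j\ge3$ we have $j\sinh(|\sigma|/2j)\le3\sinh(|\sigma|/6)$, and hence $|g_j|+|g_j'|\le Ce^{-|\sigma|/6}$. Thus $g_j$ is bounded in $H^1(\R)$, and $g_j(\sigma)=\int e^{i\sigma\tau}h_j(\tau)\,d\tau$ with $\|h_j\|_{L^1}\le C$. It follows that
$$[A,\partial_\zeta A]=j^{-2}\int_\R A^{1+ij\tau}\,Y\,A^{1-ij\tau}\,h_j(\tau)\,d\tau,$$
and the right side has norm at most $C/j$.

The integer $j$ does not depend on $\eta,\zeta$. So for each unit $\zeta$ the homogeneous cubic polynomial $P(\eta)=[A(\eta),A(\eta,\zeta)]$ is $O(1/j)$ for $|\eta|\le2$. By Markov's inequality on the segment $\eta+t\zeta$, $|t|\le1$, the derivative $\partial_\zeta P(\eta)$ is $O(1/j)$ for unit $\eta$. But $\partial_\zeta P(\eta)=[A(\eta),A(\zeta)]$, and $j\ge c\log(2+n/N)$.\eop

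\noindent{\it Proof of (\ref{dist}).} Now constants depend on $K$ and $N$, and we may assume that $n$ is large. We first arrange that (\ref{model}) applies exactly.

A quadratic form on an $l$-dimensional Euclidean space is a multiple of $|y|^2$ on some subspace of dimension $\lfloor l/2\rfloor$. Indeed, order an orthonormal eigenbasis by eigenvalue, pair the $k$-th vector with the $(l+1-k)$-th, and in each of the resulting planes choose a unit vector at which the form equals a fixed median of the eigenvalues. Apply this in turn to the $N_1=N(N+1)/2$ entries of $A$. We obtain a subspace $F_0$ of dimension $\lfloor2^{-N_1}n\rfloor$ and a matrix $A_*$ with $A(y)=|y|^2A_*$ on $F_0$.

Until the last step we write $A$ for $A_*^{-1/2}AA_*^{-1/2}$. This preserves the condition $\Gamma\ge0$ and replaces $K$ by $K^2$. Given unit vectors $\eta,\zeta$, let
$$F=\{y\in F_0:\ y\cdot\eta=y\cdot\zeta=0,\ A(y,\eta)=A(y,\zeta)=0\}.$$
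Its codimension in $F_0$ is at most $2N_1+2$, so we may take $j=\lfloor2^{-N_1-2}n\rfloor$. By (\ref{model}) and (\ref{hold}), $\|Y\|\le2jK^2$. Put $\gamma=C_2\log n/n$ with $C_2$ large. From (\ref{entry}) and homogeneity we conclude that, for $1/2\le|\eta|\le2$,
\begin{equation}\label{gap}
|v\cdot\partial_\zeta A(\eta)w|\le n^{-3}|a-b|\qquad\mbox{whenever }|a-b|\ge\gamma .
\end{equation}

Let $\cal P$ be the set of spectral projections $P={\bf 1}_{(\tau,\infty)}(A(\eta_0))$, where $|\eta_0|=1$ and $\tau$ is at distance at least $\gamma$ from the spectrum of $A(\eta_0)$. Fix such a $P$. In a ball $|\eta-\eta_0|\le\rho=c\gamma$ the spectrum of $A(\eta)$ stays at distance at least $\gamma/2$ from $\tau$, so $P(\eta)={\bf 1}_{(\tau,\infty)}(A(\eta))$ is smooth there. The entry $v\cdot(\partial_\zeta P)w$ equals $v\cdot(\partial_\zeta A)w/|a-b|$ if $\tau$ lies between $a$ and $b$, and vanishes otherwise. By (\ref{gap}), $\|P(\eta)-P\|\le Cn^{-3}\rho$. Hence $\|[P,A(\eta)]\|\le Cn^{-3}\rho$ in this ball. Since
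$$2\rho^2A(\xi)=A(\eta_0+\rho\xi)+A(\eta_0-\rho\xi)-2A(\eta_0),$$
we get $\|[P,A(\xi)]\|\le Cn^{-2}$ for {\it all} unit $\xi$. If $P'\in\cal P$ comes from $A(\xi)$, then in an eigenbasis of $A(\xi)$ the entries of $[P,P']$ are at most $\gamma^{-1}$ times those of $[P,A(\xi)]$ in modulus. Therefore
\begin{equation}\label{pp}
\|[P,P']\|\le C/n,\qquad P,P'\in{\cal P}.
\end{equation}

We now construct mutually orthogonal projections $Q_s$ with sum $I$, such that $[Q_s,P]=O(1/n)$ for all $P\in\cal P$. Start with the single projection $I$. At any stage $Q_sPQ_s$ differs from its square by $O(1/n)$, so its eigenvalues are within $O(1/n)$ of $0$ or $1$. If for some $s$ and $P$ both kinds occur on the range of $Q_s$, split $Q_s$ into the two corresponding spectral projections. These equal $Q_sP+O(1/n)$ and $Q_s(I-P)+O(1/n)$, so by (\ref{pp}) the commutator bound persists with a larger constant. The process stops after fewer than $N$ steps. At that point every $P\in\cal P$ is within $O(1/n)$ of a sum of some of the $Q_s$. Fix an orthonormal basis in which all $Q_s$ are diagonal.

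For unit $\xi$, divide the spectrum of $A(\xi)$ into clusters at the gaps of length at least $2\gamma$. Each cluster has diameter at most $2N\gamma$. So $A(\xi)$ is within $2N\gamma$ of a linear combination, with bounded coefficients, of $I$ and fewer than $N$ elements of $\cal P$. Hence $A(\xi)=\Lambda(\xi)+O(\gamma)$, where $\Lambda$ is the diagonal part of $A$ in our basis.

Finally we return to the original symbol, which equals $A_*^{1/2}\Lambda A_*^{1/2}+O(\gamma)$ on $\Sp$. Its mean is $I$, so the mean $\bar\Lambda$ of $\Lambda$ is $A_*^{-1}+O(\gamma)$. Thus $A_*^{1/2}=\bar\Lambda^{-1/2}+O(\gamma)$, and (\ref{dist}) holds with $A^0=\bar\Lambda^{-1/2}\Lambda\bar\Lambda^{-1/2}$. Theorem \ref{rigid} is proved.\eop

For one family of systems we need the precise constant. It consists of the operators of plane elasticity with $n-2$ variables added:
\begin{equation}\label{ex}
A(\xi)=|\xi|^2I+\varepsilon\begin{pmatrix}\xi_1^2-\xi_2^2&2\xi_1\xi_2\\2\xi_1\xi_2&\xi_2^2-\xi_1^2\end{pmatrix},\qquad0<\varepsilon<1 .
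\end{equation}
This symbol is normalized, and $\max_\Sp\|A-I\|=\varepsilon$.

\begin{lemma}\label{plane}
Let $n\ge9$. If $\Gamma\ge0$ for the system (\ref{ex}), then $\varepsilon\le\log(9n)/(n-6)$.
\end{lemma}

\noindent{\it Proof.} Take $F=\{x_1=x_2=0\}$ and $j=\lfloor(n-5)/2\rfloor\ge2$. For $\eta=(1,t,0,\dots,0)$ the matrix $A(\eta)$ has eigenvalues $(1\pm\varepsilon)(1+t^2)$, with eigenvectors $(1,t)$ and $(-t,1)$. Put $q=\big(\frac{1+\varepsilon}{1-\varepsilon}\big)^j$. By (\ref{model}) and (\ref{moment}),
$$(1+t^2)^{j-1}(1+qt^2)=(1-\varepsilon)^{-j}\int(x_1+tx_2)^{2j}\mu_{22}\,dx .$$
So the moments $m_k=(1-\varepsilon)^{-j}\int x_1^{2j-k}x_2^k\,\mu_{22}\,dx$ satisfy
$$m_0=1,\qquad\binom{2j}2m_2=q+j-1,\qquad\binom{2j}4m_4\le(j-1)(q+j-1).$$
Since $\mu_{22}\ge0$ we have $m_2^2\le m_0m_4$, which gives
$$q+j-1\le\frac{6j(2j-1)}{2j-3}\le18j\le9n.$$
On the other hand $q\ge e^{2j\varepsilon}\ge e^{(n-6)\varepsilon}$.\eop

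\section{Estimates for the fundamental matrix near the Laplacian}

Let $A(\xi)=|\xi|^2I+B(\xi)$ be normalized. We assume that
\begin{equation}\label{near}
\|B(\xi)\|\le\frac\ell n|\xi|^2,\qquad\mbox{where}\quad\ell\ge1,\quad\ell^2e^\ell\le c_0n,
\end{equation}
and $c_0=c_0(N)\in(0,1)$ is small. In this section $C$ and $c$ depend only on $N$. Each entry of $B$ is a quadratic form with trace zero and with eigenvalues of modulus at most $\ell/n$. Let $\Gamma_0>0$ be the fundamental solution of $-\Delta$, and put
$$\Gamma(x)=\Gamma_0(x)W(\omega),\qquad h(\omega)=\frac n2\|B(\omega)\|\le\frac\ell2 .$$

\begin{theorem}\label{pos}
If (\ref{near}) holds, then for all $u\in C_0^\infty(\R^n;\R^N)$
\begin{equation}\label{wp}
\int\sum_{k,l}A_{kl}\partial_lu\cdot\partial_k(\Gamma u)\,dx\ge\frac12|u(0)|^2+\frac14e^{-\ell/2}\int|\nabla u|^2\,\Gamma_0\,dx .
\end{equation}
\end{theorem}

The matrix $W$ need not be close to the identity. Its condition number can be of order $n/\log^2n$. The next two lemmas allow for this.

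\begin{lemma}\label{W}
We have $W\ge\frac12e^{-\ell/2}I$ and $\|W\|+\ell^{-1}|\nabla_\omega W|\le Ce^h$.
\end{lemma}

\noindent{\it Proof.} Write $A(\xi)^{-1}=\int_0^\infty e^{-s|\xi|^2}e^{-sB(\xi)}ds$. The integrand is entire in $\xi$ and has Gaussian decay when ${\rm Im}\,\xi$ is bounded. Shifting the contour by $ix/2s$, we find that its inverse Fourier transform is
$$(4\pi s)^{-n/2}e^{-|x|^2/4s}\;\E\exp\Big(-sB\Big(\frac Z{\sqrt{2s}}+\frac{ix}{2s}\Big)\Big),$$
where $Z$ is a standard Gaussian vector in $\R^n$. Put $x=\omega$, substitute $\sigma=1/4s$ and integrate. We obtain
\begin{equation}\label{gauss}
W(\omega)=\E\exp\Big(\sigma B(\omega)-i\sqrt{2\sigma}\,B(\omega,Z)-\tfrac12B(Z)\Big).
\end{equation}
Here $\sigma$ is independent of $Z$ and has density proportional to $\sigma^{n/2-2}e^{-\sigma}$. In other words, $2\sigma$ is distributed as a sum of $n-2$ squares of independent standard Gaussians.

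Write the exponent in (\ref{gauss}) as $H+X$ with $H=(\frac n2-1)B(\omega)$. Then $\|H\|\le h$ and $\E X=0$. Each entry of $\sqrt nX/\ell$ is a sum of three terms. The first and the last are distributed as $n^{-1/2}\sum\lambda_k(Z_k^2-1)$ with $|\lambda_k|\le1$. The middle one is at most $\sigma/n+g^2/2$ in modulus, where $g$ is a centred Gaussian of variance at most one. Since $\E e^{t(Z_1^2-1)}\le e^{2t^2}$ for $|t|\le1/4$, H\"older's inequality gives
$$\E\exp\big(c\sqrt n\,\|X\|/\ell\big)\le C.$$
As $\ell/\sqrt n\le\sqrt{c_0}$ is small, it follows that $\E e^{2\|X\|}\le C$ and $\E\|X\|^2e^{\|X\|}\le C\ell^2/n$.

The derivative of $t\mapsto e^{H+tX}$ at $t=0$ is linear in $X$, so it has mean zero. The second derivative has norm at most $\|X\|^2e^{h+\|X\|}$ on $[0,1]$. Hence
$$\|W-e^H\|\le Ce^h\ell^2/n\le Cc_0e^{-\ell/2}.$$
Since $e^{-\ell/2}I\le e^H\le e^hI$, both bounds for $W$ follow.

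The derivative of the exponent in (\ref{gauss}) along a unit tangent vector $\tau$ is $2\sigma B(\omega,\tau)-i\sqrt{2\sigma}B(\tau,Z)$. Its mean square is at most $C\ell^2$. The Cauchy--Schwarz inequality then gives $\|\partial_\tau W\|\le C\ell e^h$.\eop

\begin{lemma}\label{poin}
If $w\in C^1(\Sp)$ is real and has mean zero, then
$$\|e^hw\|_{L^2(\Sp)}\le Cn^{-1/2}\|\nabla_\omega w\|_{L^2(\Sp)}.$$
\end{lemma}

\noindent{\it Proof.} Let $q$ be an entry of $nB/\ell$. It is a spherical harmonic of degree two, so $-\Delta_\Sp q=2nq$. Also $|\nabla_\omega q|\le2$. Multiplying by $qw^2$ and integrating, we get
$$2n\|qw\|_{L^2}^2\le4\|w\|_{L^2}^2+4\|qw\|_{L^2}\|\nabla_\omega w\|_{L^2}.$$
Together with the Poincar\'e inequality $(n-1)\|w\|_{L^2}^2\le\|\nabla_\omega w\|_{L^2}^2$, this gives
$$\|qw\|_{L^2}\le Cn^{-1}\|\nabla_\omega w\|_{L^2}.$$
By convexity $e^h\le1+(2h/\ell)e^{\ell/2}\le1+\sqrt n\sum|q|$, where the sum is over the $N^2$ entries. The lemma follows.\eop

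\noindent{\it Proof of Theorem \ref{pos}.} The integrand on the left of (\ref{wp}) equals
$$\sum_{k,l}A_{kl}\partial_lu\cdot\Gamma\partial_ku+\sum_l\partial_lu\cdot J_lu,\qquad J_l=\sum_kA_{kl}\partial_k\Gamma .$$
By Lemma \ref{W} and (\ref{near}) the first sum is at least
$$\Big(\frac12e^{-\ell/2}-\frac{C\ell}ne^{\ell/2}\Big)\Gamma_0|\nabla u|^2\ge\Big(\frac12-Cc_0\Big)e^{-\ell/2}\,\Gamma_0|\nabla u|^2.$$
We have $\sum\partial_lJ_l=-\delta I$, where $\delta$ is the Dirac mass. So the symmetric parts of the matrices $J_l$ contribute exactly $\frac12|u(0)|^2$.

The skew parts contribute at most $N^2$ terms of the form $\int g\,V\cdot\nabla f\,dx$. Here $f,g$ are components of $u$, and $V_l$ is a fixed entry of the skew part of $J_l$. The field $V$ is divergence free in all of $\R^n$, and so it has zero flux through the spheres centred at $0$. Since $\partial_l\Gamma$ is symmetric, only $B$ contributes to $V$. By Lemma \ref{W},
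$$|V|\le C\frac\ell n|\nabla\Gamma|\le C\ell\,e^h\,\Gamma_0/r .$$
As in \cite{LM}, we split off the spherical means $\bar f(r)$ and $\bar g(r)$. Integration by parts and the vanishing of the flux give
$$\int g\,V\cdot\nabla f\,dx=\int(g-\bar g)\,V\cdot\nabla f\,dx-\int(f-\bar f)\,V\cdot\nabla\bar g\,dx .$$
Apply Lemma \ref{poin} on each sphere, and note that $\nabla\bar g$ has no larger $L^2$ norm there than $\nabla g$. The right side is then bounded in modulus by $C\ell n^{-1/2}\int|\nabla u|^2\Gamma_0\,dx$. Since $\ell n^{-1/2}\le\sqrt{c_0}\,e^{-\ell/2}$, we obtain (\ref{wp}) for small $c_0$.\eop

\section{The $L^p$ Dirichlet problem}

We use the following known facts, valid for every system (\ref{sys}), (\ref{ell}) and every $D$; see \cite{G} and \cite[Theorems 1.3 and 1.4]{S2}. The Dirichlet problem is $L^p$ solvable for $p$ in a neighbourhood of $2$, and the solution is unique among those with $u^*\in L^p$. If $f$ is Lipschitz, the solution has $(\nabla u)^*\in L^2(\partial D)$, and so it belongs to $H^1(D)$.

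\begin{definition}
We call $D$ a notched domain if $\partial D\setminus\{0\}$ is smooth and, for some $e$ and $\theta$, $D$ is contained in ${\cal K}_{e,\theta}$ and coincides with it near the origin.
\end{definition}

An example is the intersection of ${\cal K}_{e,\theta}$ with the unit ball, with its rim rounded off. We can now state the main results.

\begin{theorem}\label{main}
Let $L$ be a normalized system satisfying (\ref{ell}). Suppose that on each notched domain either the weak maximum principle holds, or the Dirichlet problem is $L^p$ solvable for all large finite $p$. Then $\Gamma\ge0$, and
\begin{itemize}
\item[(a)] for all unit vectors $\xi,\eta$,
$$\|A(\xi)A(\eta)-A(\eta)A(\xi)\|\le\frac{C(K)}{\log(2+n/N)};$$
\item[(b)] there is a normalized decoupled symbol $A^0$ such that
$$\max_{|\xi|=1}\|A(\xi)-A^0(\xi)\|\le C(K,N)\,\frac{\log n}n .$$
\end{itemize}
If one of these conclusions fails, then on some notched domain there is an unbounded solution of the $L^2$ Dirichlet problem whose data are smooth and vanish near the vertex.
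\end{theorem}

\begin{theorem}\label{radius}
Let $N\ge2$ and let $n$ be large, depending on $N$.
\begin{itemize}
\item[(a)] Suppose that $L$ is normalized and
$$\max_{|\xi|=1}\|A(\xi)-I\|\le\frac{\log n-2\log\log n-C(N)}n .$$
Then on every bounded Lipschitz domain with connected boundary the weak maximum principle holds, and the Dirichlet problem is uniquely $L^p$ solvable for $2-\varepsilon(L,D)<p\le\infty$.
\item[(b)] Whenever $\log(9n)/(n-6)<\varepsilon<1$, there are a normalized system with $\max_{|\xi|=1}\|A(\xi)-I\|=\varepsilon$ and a notched domain on which the weak maximum principle fails and $L^p$ solvability fails for all large $p$.
\end{itemize}
\end{theorem}

\noindent{\it Proof of Theorem \ref{main} and Theorem \ref{radius}(b).} Suppose that some $\Gamma(e)$ has a negative eigenvalue. Take $r^\lambda\psi$ from Theorem \ref{cone} and a notched domain $D\subset{\cal K}_{e,\theta}$. Fix a ray in the cone on which $\psi\ne0$. Either the real or the imaginary part of $r^\lambda\psi$, call it $u$, satisfies
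\begin{equation}\label{blow}
|u(x_k)|\ge c|x_k|^{{\rm Re}\,\lambda}
\end{equation}
along a sequence $x_k\to0$ on this ray. The boundary values $f$ of $u$ are smooth and vanish near $0$. Also $u^*(z)\le C|z|^{{\rm Re}\,\lambda}$, which is in $L^2(\partial D)$. So $u$ is the unique solution of the $L^2$ problem with data $f$, and it is unbounded.

If the problem were $L^p$ solvable for some $p>2$, uniqueness in $L^2$ would give $u^*\in L^p$. Then $|u(x)|\le C\,{\rm dist}(x,\partial D)^{-(n-1)/p}$. This contradicts (\ref{blow}) when $p>(n-1)/|{\rm Re}\,\lambda|$.

Theorem \ref{main} now follows from Theorem \ref{rigid}. For Theorem \ref{radius}(b), apply Lemma \ref{plane} to (\ref{ex}) and append $N-2$ Laplace equations.\eop

For Theorem \ref{radius}(a) we need decay at the boundary. It follows from Theorem \ref{pos} by the argument of \cite{LM}, which we include. From now on constants may depend on $L$ and $D$. Denote by $B_r(z)$ the ball of radius $r$ about $z$, and put $\Delta_r(z)=B_r(z)\cap\partial D$.

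\begin{lemma}\label{decay}
Assume (\ref{near}). There are $r_0,\alpha>0$ with the following property. Let $z\in\partial D$ and $R\le r_0$, and let $u\in H^1(D)$ be a solution of (\ref{sys}) vanishing on $\Delta_R(z)$. Then for $x\in D\cap B_{R/8}(z)$
$$|u(x)|^2\le C\Big(\frac{|x-z|}R\Big)^{2\alpha}R^{-n}\int_{D\cap B_R(z)}|u|^2 .$$
\end{lemma}

\noindent{\it Proof.} Take $z=0$ and extend $u$ by zero to $B_R$. Let $r\le R/4$ and $|y|\le r/2$. Let $\varrho$ be a smooth probability density supported in $B_{r/4}(y)$, and put $\Psi=\Gamma*\varrho$. Averaging the translates of (\ref{wp}) gives
$$\int\sum A_{kl}\partial_lv\cdot\partial_k(\Psi v)\ge\frac12\int|v|^2\varrho+c\int|\nabla v|^2\,(\Gamma_0*\varrho).$$
Since $\Psi$ is smooth, this holds for all compactly supported $v\in H^1$.

Take $v=\chi u$, where $\chi\in C_0^\infty(B_{2r})$ is a standard cut-off equal to one on $B_r$. Subtract from the left side the integral $\int\sum A_{kl}\partial_lu\cdot\partial_k(\chi^2\Psi u)$, which is zero. The remaining integrand is supported in $B_{2r}\setminus B_r$ and is at most $Cr^{2-n}(|\nabla u|^2+r^{-2}|u|^2)$. As $D$ is Lipschitz, $u$ vanishes on a fixed portion of this annulus, so Poincar\'e's inequality applies. Letting $\varrho$ concentrate at $y$, we obtain
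$$|u(y)|^2+\int_{B_r}\frac{|\nabla u|^2}{|x-y|^{n-2}}\,dx\le Cr^{2-n}\int_{B_{2r}\setminus B_r}|\nabla u|^2dx$$
for $y\in D$, and the same without the first term for $y=0$.

Hence $\Phi(r)=\int_{B_r}|\nabla u|^2|x|^{2-n}dx$ is finite and $\Phi(r)\le C(\Phi(2r)-\Phi(r))$. Iteration gives $\Phi(r)\le C(r/R)^{2\alpha}\Phi(R/2)$ for $r\le R/2$. The last display also gives $|u(y)|^2\le C\Phi(4|y|)$ and $\Phi(R/2)\le CR^{2-n}\int_{B_{R/2}}|\nabla u|^2$. Caccioppoli's inequality finishes the proof.\eop

\noindent{\it Proof of Theorem \ref{radius}(a).} Condition (\ref{near}) holds with $\ell=\log n-2\log\log n+\log c_0$. We combine Lemma \ref{decay} with the $L^2$ estimate, in the spirit of the three-dimensional arguments in \cite{DK,PV}. Let $x\in D$, let $z$ be a nearest boundary point, and let $d=|x-z|$. We claim that the solution with data $f\in L^2(\partial D)$ satisfies
\begin{equation}\label{point}
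|u(x)|\le C\sum_{k=0}^\infty2^{-k\alpha}\Big(\frac1{|\Delta_{2^kd}(z)|}\int_{\Delta_{2^kd}(z)}|f|^2\Big)^{1/2}.
\end{equation}
By density we may assume that $f$ is Lipschitz.

Any solution $v$ with data $g$ has $|v(x)|\le v^*$ on $\Delta_d(z)$. Therefore
\begin{equation}\label{l2}
|v(x)|^2\le Cd^{1-n}\|g\|_{L^2}^2 .
\end{equation}
This proves (\ref{point}) when $16d>r_0$. Otherwise put $R_k=2^{k+4}d$, and let $m$ be the largest integer with $R_m\le r_0$. Choose Lipschitz functions $0\le\chi_k\le1$, equal to one on $B_{R_k}(z)$ and supported in $B_{2R_k}(z)$, and write
$$f=\chi_0f+\sum_{k=0}^mf_k,\qquad f_k=(\chi_{k+1}-\chi_k)f\ \ (k<m),\qquad f_m=(1-\chi_m)f.$$
To the first piece we apply (\ref{l2}). The solution $u_k$ with data $f_k$ vanishes on $\Delta_{R_k}(z)$, and
$$\int_{D\cap B_{R_k}(z)}|u_k|^2\le CR_k\|u_k^*\|_{L^2}^2\le CR_k\|f_k\|_{L^2}^2 .$$
Lemma \ref{decay} gives $|u_k(x)|\le C2^{-k\alpha}R_k^{(1-n)/2}\|f_k\|_{L^2}$. Summing in $k$, and noting that $R_m$ is comparable to the diameter of $D$, we obtain (\ref{point}).

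By (\ref{point}), $u^*\le C({\cal M}|f|^2)^{1/2}$, where $\cal M$ is the Hardy--Littlewood maximal operator on $\partial D$. This gives solvability for $2<p\le\infty$. Uniqueness follows from the case $p=2$, and the remaining exponents are covered by the facts quoted above. If $f$ is continuous, we apply (\ref{point}) to $f-f(z)$ and see that $u(x)-f(z)\to0$ uniformly as $d\to0$. So $u\in C(\overline D)$, and the weak maximum principle holds.\eop

We finish by showing that Theorem \ref{main} is sharp in two respects.

First, the commutators in (a) need not be small when $N$ is comparable to $n$. For the Lam\'e system with Poisson ratio $\nu<1/2$ we have $N=n$ and
$$A(\xi)=\frac{|\xi|^2I+\beta\,\xi\xi^T}{1+\beta/n},\qquad\beta=\frac1{1-2\nu}.$$
This system satisfies (\ref{ell}) with $K=1+\beta$, and by \cite[Theorem 4.1]{DM} it satisfies the weak maximum principle on every notched domain. If $\xi$ and $\eta$ are unit vectors at an angle $\pi/4$, the norm of the commutator tends to $\beta^2/2$ as $n\to\infty$.

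Second, the rate in (b) cannot be improved for any $N\ge2$. Take (\ref{ex}) with $\varepsilon=\log n/(2n)$ and append $N-2$ Laplace equations. For large $n$, Theorem \ref{radius}(a) applies. For $\xi=e_1$ and $\eta=(e_1+e_2)/\sqrt2$, the matrices $A(\xi)-I$ and $A(\eta)-I$ have norm $\varepsilon$, and their commutator has norm $2\varepsilon^2$. If they are within $\delta$ of a commuting pair, then $2\varepsilon^2\le4\varepsilon\delta+2\delta^2$. Hence $\delta\ge\varepsilon/3=\log n/(6n)$.

\begin{thebibliography}{99}

\bibitem{AES} W. Arendt, A. F. M. ter Elst and M. Sauter, {\it Elliptic systems generating a positive semigroup are decoupled}, arXiv:2509.19055.

\bibitem{D} B. Dahlberg, {\it Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977), 275--288.

\bibitem{DK} B. Dahlberg and C. Kenig, {\it $L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains}, in: Analysis and Partial Differential Equations, Lecture Notes in Pure and Appl. Math. 122, Dekker, 1990, 621--634.

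\bibitem{DKV} B. Dahlberg, C. Kenig and G. Verchota, {\it Boundary value problems for the systems of elastostatics in Lipschitz domains}, Duke Math. J. 57 (1988), 795--818.

\bibitem{DM} M. Dindo\v s and V. Maz'ya, {\it $L^p$ solvability of the stationary Stokes problem on domains with conical singularity in any dimension}, arXiv:1007.5495.

\bibitem{G} W. Gao, {\it Layer potentials and boundary value problems for elliptic systems in Lipschitz domains}, J. Funct. Anal. 95 (1991), 377--399.

\bibitem{GRS} H.-Ch. Grunau, G. Romani and G. Sweers, {\it Differences between fundamental solutions of general higher order elliptic operators and of products of second order operators}, arXiv:1902.06503.

\bibitem{LM} G. Luo and V. Maz'ya, {\it Wiener type regularity of a boundary point for the 3D Lam\'e system}, arXiv:0901.3186.

\bibitem{MK} V. Maz'ya and G. Kresin, {\it On the maximum principle for strongly elliptic and parabolic second order systems with constant coefficients}, Math. USSR-Sb. 53 (1986), 457--479.

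\bibitem{MN} V. Maz'ya and S. Nazarov, {\it The vertex of a cone can be nonregular in the Wiener sense for a fourth-order elliptic equation}, Math. Notes 39 (1986), 14--16.

\bibitem{MNP} V. Maz'ya, S. Nazarov and B. Plamenevskii, {\it On the singularities of solutions of the Dirichlet problem in the exterior of a slender cone}, Mat. Sb. (N.S.) 122 (1983), 435--457.

\bibitem{MS} V. Milman and G. Schechtman, {\it Asymptotic Theory of Finite Dimensional Normed Spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{PV} J. Pipher and G. Verchota, {\it A maximum principle for biharmonic functions in Lipschitz and $C^1$ domains}, Comment. Math. Helv. 68 (1993), 385--414.

\bibitem{S1} Z. Shen, {\it A note on the Dirichlet problem for the Stokes system in Lipschitz domains}, Proc. Amer. Math. Soc. 123 (1995), 801--811.

\bibitem{S2} Z. Shen, {\it The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains}, Math. Res. Lett. 13 (2006), 143--159; arXiv:math/0411120.

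\end{thebibliography}

\end{document}
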